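\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{retheorem}[1]{\par\medskip\noindent\textbf{Theorem \ref{#1} (Restated).}\ \itshape}{\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}[1]{\langle#1\rangle}

\begin{document}

\title[Intersections of Cantor sets and Palis' conjecture]{On the intersection of Cantor sets and Palis' conjecture for affine sets}
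\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Palis (1987) conjectured that the set of translations for which two affine Cantor sets meet either has Lebesgue measure zero or contains an interval. This is true for Cantor sets defined by digits in a common base, the setting of Kenyon and Peres.

In this paper we disprove the conjecture. We take one Cantor set in base $3^u$ and one in base $5$, and rescale the second so that their arithmetic difference is a Cantor set of positive measure. The main tool is an induction on scales which produces points of the intersection at nearly resonant scalings. It also shows that, for the same two sets, the difference contains an interval whenever the scaling is rational.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

This paper concerns the translations $z$ for which two Cantor sets $K+z$ and $K'$ meet. These translations form the arithmetic difference $K'-K$. We consider \textbf{affine} Cantor sets, that is, attractors of finitely many affine contractions which map the convex hull of the attractor to disjoint intervals.

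The best understood case is that of two sets defined by restricting digits in the same base $b$. Extending a result of Hawkes \cite{Hawkes}, Kenyon and Peres \cite{KP} identified the dimension of the typical intersection with a normalized Lyapunov exponent, and Alibabaei \cite{Ali} recently evaluated this exponent in many new cases. Their formula has one exceptional case, in which almost every intersection is empty. Nothing lies between the two cases. Indeed, modulo $1$ the difference is closed and invariant under $x\mapsto bx$, so by ergodicity it is either null or the whole circle. In the latter case $K'-K$ contains an interval by Baire's theorem.

Motivated by homoclinic bifurcations, Palis proposed that this dichotomy is general.

\begin{conjecture}[Palis \cite{Palis}; see also \cite{PT}]\label{conj:Palis}
If $K$ and $K'$ are affine Cantor sets, then $K'-K$ has Lebesgue measure zero or contains an interval.
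\end{conjecture}

He also conjectured the dichotomy for generic pairs of nonlinear dynamically defined Cantor sets, and this was proved by Moreira and Yoccoz \cite{MY}. Genericity is needed there, since Sannami \cite{Sannami} constructed a smooth nonlinear counterexample; see also \cite{BPV}. Such constructions adjust infinitely many ratios, whereas an affine Cantor set has only finitely many parameters.

For affine sets, intervals can be obtained from the gap lemma of Newhouse \cite{Newhouse} or, in the homogeneous case, after a perturbation \cite{Takahashi}. Positive measure is known for almost every parameter in suitable families \cite{Solomyak}. When the contraction ratios are multiplicatively independent, Peres and Shmerkin \cite{PSh} determined the dimension of the difference. On the negative side, Nazarov, Peres and Shmerkin \cite{NPS} used near coincidences between the scales of two such sets to find scalings at which the convolution of the natural measures is singular. In the plane there are self-similar sets of positive measure with empty interior \cite{CJPPS}. To our knowledge, Conjecture \ref{conj:Palis} has remained open.

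\subsection{Main results with examples}

Let $a=3^u$, and put
\[
K_1=\Big\{\sum_{n\ge1}\frac{d_n}{a^n}\ \Big|\ d_n\in\{0,1,\dots,\tfrac{a-1}{2}\}\Big\},\qquad
K_2=\Big\{\sum_{p\ge1}\frac{y_p}{5^p}\ \Big|\ y_p\in\{0,1\}\Big\}.
\]
Their convex hulls are $[0,\frac12]$ and $[0,\frac14]$. For every $t>0$, both $K_1$ and $tK_2$ are affine Cantor sets. Since $K_1=\frac12-K_1$, the difference $tK_2-K_1$ is a translate of the sum $K_1+tK_2$, and we work with the sum.

\begin{theorem}\label{thm:main}
For every sufficiently large $u$, there is a dense set of $t>0$ for which $K_1+tK_2$ has positive Lebesgue measure and empty interior. In particular, Conjecture \ref{conj:Palis} is false.
\end{theorem}

Both alternatives of the conjecture also occur densely in this family.

\begin{theorem}\label{thm:rational}
For every sufficiently large $u$ the following hold.
\begin{enumerate}
\item For every rational $t>0$, the set $K_1+tK_2$ contains an interval.
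\item For a residual set of $t>0$, it has Lebesgue measure zero.
\end{enumerate}
\end{theorem}

Part (2) is elementary. It shows that the intervals in part (1) cannot come from an argument that is stable under perturbation of $t$, such as the gap lemma. The next example explains where the gaps come from.

\begin{example}\label{ex:gaps}
Let $m,n\ge0$. If $t=5^ma^{-n}$, then
\[
a^n(K_1+tK_2)\subset\Z+K_1+K_2\subset\Z+[0,\tfrac34].
\]
So the sum has periodic gaps, which occupy a quarter of the line.

Now let $t=(5^\kappa-1)5^ma^{-n}$ with $\kappa\ge1$. For $y\in K_2$ put $y'=\sum_{p\ge1}y_{m+p}5^{-p}$ and $y''=\sum_{p\ge1}y_{m+\kappa+p}5^{-p}$. Then
\begin{equation}\label{eq:two}
a^nty\equiv y''-y' \pmod 1.
\end{equation}
Since $0\le y'-5^{-\kappa}y''\le\frac14(1-5^{-\kappa})$, we have $|y''-y'|\le\frac14(1-5^{-\kappa})$. Hence
\begin{equation}\label{eq:gap}
(K_1+tK_2)\cap a^{-n}\big(\tfrac34+\Z\big)=\varnothing .
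\end{equation}
The gaps exhibited here occupy only the proportion $\frac12 5^{-\kappa}$ of the line.
\end{example}

For each $\kappa$, the parameters of the second kind are dense. We will take a rapidly converging sequence of them with $\kappa\to\infty$. Then \eqref{eq:gap} gives empty interior in the limit, and the gaps cost a summable amount of measure.

The difficulty is to show that no further measure is lost. These parameters form a countable set, so theorems about almost every $t$ say nothing about them. Moreover, for every $t$ the scales $a^{-i}$ and $t5^{-p}$ come arbitrarily close to each other infinitely often, and each near coincidence threatens to open gaps of the first kind. In \S\ref{sec:res} we show that strong coincidences are far apart. In \S\ref{sec:steer} we cross each of them by making a suitable choice of much earlier digits of $y$. In \S\ref{sec:gaps} we cross the coincidences that were placed on purpose.

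Several ideas come from earlier work. Near coincidences of scales are exploited in \cite{NPS}, and in the recent proof that the sumset in Erd\H{o}s Problem 125 has lower density zero \cite{Erdos}. Lemma \ref{lem:baker} adapts Stewart's argument on digits in two bases \cite{Stewart}. Section \ref{sec:steer} treats an avoidance problem for a lacunary sequence, as in \cite{PSchlag}, and is organized like a multiscale analysis \cite{FS}. Lemma \ref{lem:three} is a borderline case of the gap lemma \cite{Newhouse,Astels}. The only deep result we use is the lower bound for linear forms in logarithms.

\begin{remark}
We have not computed how large $u$ must be. Our theorems do not decide whether the dichotomy holds for \emph{generic} pairs of affine Cantor sets.
\end{remark}

\section{Resonances}\label{sec:res}

\subsection{Choice of scales}

We first fix a large integer $M$, and then take $u$ large depending on $M$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, independent of $M$, $u$, $k$ and $t$. Put $R_0=\frac12\log a$ and, for $k\ge0$,
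\[
M_k=(k+1)M,\qquad R_k=R_{k-1}^{M_k^2},\qquad H_k=R_{k-1}^3,\qquad S_k=\exp(R_{k-1}^2).
\]
For $k=0$ the second relation defines $R_{-1}$. We have $R_{-1}\to\infty$ as $u\to\infty$, and $R_{k-1}\ge R_{-1}^{2^k}$. Thus $C^k$ and any fixed power of $M_k$ are small compared with $R_{k-1}$, uniformly in $k\ge0$. In particular,
\begin{equation}\label{eq:scales}
R_{k+1}^{10}\le S_k\quad(k\ge0),\qquad \sum_{k\ge1}\frac{R_k}{S_{k-1}}\le10^{-3}.
\end{equation}

\begin{definition}\label{def:res}
A number $N>0$ is \textbf{$k$-resonant} if there are sums $U=\sum_j n_j3^{e_j}$ and $V=\sum_j n'_j5^{e'_j}$ such that
\begin{equation}\label{eq:res}
e^{-H_k}\le|U|\le e^{H_k},\qquad |UN-V|\le e^{-R_k}|U|N .
\end{equation}
Here each sum has at most $M_k$ terms, the exponents are arbitrary integers, and the coefficients are integers of absolute value at most $e^{H_k}$. We say that $N$ is \textbf{widely $k$-resonant} if this holds with $3e^{-R_k}$ in place of $e^{-R_k}$.
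\end{definition}

Both notions are invariant under $N\mapsto5^{\pm1}N$. If $N(1+\delta)$ is $k$-resonant and $|\delta|\le e^{-R_k}$, then $N$ is widely $k$-resonant.

\subsection{Separation of resonances}

We use the following special case of the theorem of Baker and W\"ustholz \cite{BW}. Let $T\ge1$ and $B\ge2$. Let $r$ be a positive rational with numerator and denominator at most $e^T$, and let $f,g$ be integers of absolute value at most $B$. If $3^f5^gr\ne1$, then
\begin{equation}\label{eq:BW}
|3^f5^gr-1|\ge\exp(-CT\log B).
\end{equation}

\begin{lemma}\label{lem:baker}
Let $\Delta\ge1$ be an integer. If $N$ and $a^\Delta N$ are both widely $k$-resonant, then $\Delta\notin[R_k/u,\,S_k]$.
\end{lemma}

\begin{proof}
Suppose otherwise, and put $q=u\Delta$. Then $q\ge R_k$ and $\log q\le2R_{k-1}^2$. Let $U,V$ and $U',V'$ be the sums for $N$ and $3^qN$. They are non-zero, and
\begin{equation}\label{eq:four}
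3^q\,\frac{U'V}{UV'}=1+O(e^{-R_k}).
\end{equation}
After deleting terms, we may assume that none of the four sums has a vanishing non-empty subsum. In a sum with base $b\in\{3,5\}$ and largest exponent $e_{\max}$, define the depth of a term $nb^e$ to be $(e_{\max}-e)\log b$.

There are at most $4M_k$ depths in all. So for some $T=H_k^j$ with $1\le j\le4M_k+1$, no depth lies in $(T,H_kT]$. Note that $H_kT\le R_{k-1}^{12M_k+6}\le R_k\le q$ when $M$ is large.

In each sum keep only the terms of depth at most $T$. What remains is $nb^e$, where $e$ is the smallest remaining exponent and $n$ is an integer with $1\le|n|\le e^{3T}$. This truncation has relative error at most $e^{3T-H_kT}$. For $U$ and $U'$, the first condition in \eqref{eq:res} gives $|e|\le5T$. Thus \eqref{eq:four} becomes
\[
3^f5^gr=1+O(e^{3T-H_kT}),\qquad |f-q|\le10T,\quad |g|\le Cq,
\]
where $r>0$ has numerator and denominator at most $e^{6T}$. The $3$-adic valuation of the left side is at least $q-16T>0$, so it is not $1$. By \eqref{eq:BW}, its distance from $1$ is at least $\exp(-CTR_{k-1}^2)$. This is a contradiction, because $H_k=R_{k-1}^3$.
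\end{proof}

Now fix $t>0$. We call the integers $i$ \textbf{levels}, and put $N_i=ta^i$.

\begin{definition}
The \textbf{class} of a level $i$ is the least $k\ge0$ such that $N_i$ is not $k$-resonant, and is $\infty$ if there is no such $k$. A level $i$ of finite class $k\ge1$ \textbf{shadows} the levels in $(i-2R_k,i)$. A level which is not shadowed is a \textbf{cut}. Wide classes and wide cuts are defined in the same way from wide resonance.
\end{definition}

\begin{lemma}\label{lem:sep}
Let $k\ge1$. The following statements hold, and so do their wide versions.
\begin{enumerate}
\item Two distinct levels of class at least $k$ are more than $S_{k-1}$ apart. In particular, at most one level has infinite class.
\item Let $i_*$ have class at least $k$, and let $Y>0$. At most $4Y/S_{k-1}$ levels $i\ne i_*$ of class $k$ satisfy $|i-i_*|\le Y+2R_k$. Hence at most $8YR_k/S_{k-1}$ levels within distance $Y$ of $i_*$ are shadowed by a level $i\neq i_*$ of class $k$.
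\item If $i_*$ has infinite class, then all but at most $Y/100$ of the levels within distance $Y$ of $i_*$ are cuts.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $R_0/u<1$ and $R_{j+1}\le S_j$. So the intervals $[R_j/u,S_j]$ with $0\le j<k$ cover $[1,S_{k-1}]$, and (1) follows from Lemma \ref{lem:baker}. By (1), the number of levels $i$ in (2) is at most $2(Y+2R_k)/S_{k-1}$, and it is zero if $Y<2R_k$. This gives (2). Summing over $k$ and using \eqref{eq:scales} gives (3).
\end{proof}

\section{Steering method}\label{sec:steer}

\subsection{Introducing the method}

Write $\{x\}$ for the fractional part of $x$, and $\dist{x}$ for its distance to $\Z$. We have
\[
K_1=\big\{x\in[0,1)\ \big|\ \{a^ix\}\le\tfrac12\text{ for all }i\ge0\big\}.
\]
To show that $z\in K_1+tK_2$, we must choose the digits of $y\in K_2$ so that $z-ty$ satisfies all these inequalities.

Let $p_i$ be the integer with $N_i5^{-p_i}\in(\frac1{25},\frac15]$. Put $y_p=0$ for $p\le0$, and define the \textbf{phase}
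\[
\theta_i=a^iz-N_i\sum_{p\le p_i}y_p5^{-p}\ \in\ \T=\R/\Z .
\]
The phases satisfy
\begin{equation}\label{eq:rec}
\theta_i=a\theta_{i-1}-\sum_{p_{i-1}<p\le p_i}y_pN_i5^{-p}.
\end{equation}
The digits after $p_i$ contribute between $0$ and $\frac1{20}$ to $N_iy$. So, whatever those digits are,
\begin{equation}\label{eq:good}
\theta_i\in J:=[\tfrac15,\tfrac3{10}]\quad\Longrightarrow\quad\{a^i(z-ty)\}\in[\tfrac18,\tfrac38].
\end{equation}
From now on we regard \eqref{eq:rec} as a recursion on $\T$ which is controlled by the digits $y_p\in\{0,1\}$. The goal of this section is the following.

\begin{proposition}\label{prop:cover}
Let $i_0$ be a cut and $i_0<i_1\le\infty$. Suppose that all levels in $(i_0,i_1]$ have finite class. Then, for every initial phase $\theta_{i_0}$, the digits after $p_{i_0}$ can be chosen so that $\theta_i\in J$ for all levels $i\in(i_0,i_1]$.
\end{proposition}

We will choose the digits at random. Let $e_l(\theta)=\exp(2\pi\sqrt{-1}\,l\theta)$. We work in the Banach algebra of functions on $\T$ with norm $\norm{f}=\sum_l|\hat f(l)|$. Let $F_if(\theta)$ be the mean of $f(\theta_i)$ when $\theta_{i-1}=\theta$ and the digits in \eqref{eq:rec} are uniformly distributed. Then
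\begin{equation}\label{eq:F}
F_ie_l=m_i(l)\,e_{al},\qquad m_i(l)=\prod_{p_{i-1}<p\le p_i}\frac{1+e_{-l}(N_i5^{-p})}{2}.
\end{equation}
Fix a smooth function $w\ge0$, supported in $J$, with integral $1$. Fix $\gamma>0$ such that
\[
\cos(\pi/60)\le1-8\gamma,\qquad |\hat w(j)|\le1-8\gamma\quad(j\ne0).
\]
Constants that depend only on $w$ and $\gamma$ count as absolute.

To each level $i$ of finite class $k$ we attach a \textbf{block}, which is an interval of at most $2R_k$ levels ending at $i$, and an operator $P_i$. The definition is by induction on $k$.

If $k=0$, the block is $\{i\}$, and we put $G_i=F_i$. If $k\ge1$, take the block ending at $i-1$, then the block ending just before that one, and so on, until at least $R_k$ levels are covered. By Lemma \ref{lem:sep}(1), these blocks have class less than $k$. Together with $\{i\}$ they form the block of $i$, whose length is at most $1+R_k+2R_{k-1}\le2R_k$. If their right ends are $j_1<\dots<j_s=i-1$, put $G_i=P_{j_1}\cdots P_{j_s}F_i$. In both cases, define
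\begin{equation}\label{eq:P}
P_if=\frac{G_i(wf)}{Z_i},\qquad Z_i=G_iw .
\end{equation}
We must prove that $Z_i>0$. Once this is known, $P_if(\theta)$ is the mean of $f(\theta_i)$ for a probability distribution on the digits of the block, which depends on the incoming phase $\theta$. Under this distribution, every phase in the block lies in $J$.

The induction requires more information about $P_i$. Consider an interval of levels $(n',n]$. A real number $\xi$ is \textbf{free} on it if
\[
\dist{\xi5^{-p}}\le\tfrac1{12}\qquad(p_{n'}\le p\le p_n).
\]
In that case the multiple of $5^p$ nearest to $\xi$ is the same for all these $p$. So $\dist{\xi5^{-p}}$ is divided by $5$ each time $p$ increases by one. An integer frequency $l$ at level $n$ is called free if $\xi=lN_n$ is free. Put
\[
\beta_n(l)=\dist{lN_n5^{-p_n}},\qquad \psi_n(l)=1-\gamma\min\big\{1,\sqrt{12\beta_n(l)}\big\},\qquad \norm{f}_n=\sum_l|\hat f(l)|\psi_n(l).
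\]
Thus $(1-\gamma)\norm f\le\norm f_n\le\norm f$. Write $l^*=a^{n-n'}l$. If $l$ is free on $(n',n]$, then $\beta_n(l)\le\beta_{n'}(l^*)/4$, and so
\begin{equation}\label{eq:gain}
\psi_n(l)-\psi_{n'}(l^*)\ge\gamma\sqrt{\beta_{n'}(l^*)} .
\end{equation}
In this case we also put $m(l)=\prod_{n'<j\le n}m_j(a^{n-j}l)$. The geometric decay of $\dist{\xi 5^{-p}}$ gives $0.99\le|m(l)|\le1$.

\begin{proposition}\label{prop:core}
There are absolute constants $C_0,C_1\geq 1$, and numbers
\[
6\gamma=\gamma_0\ge\gamma_1\ge\dots\ge\gamma,\qquad 0=\lambda_{-1}\le\lambda_0\le\lambda_1\le\dots\le\tfrac12,
\]
with the following property. Let $i$ have finite class $k$ and block $(n',n]$, where $n=i$. Then $Z_i>0$, and $T=P_i$ satisfies the following for every $l\in\Z$.
\begin{enumerate}
\item[(i)] If $l$ is not free on $(n',n]$, then $\norm{Te_l}_{n'}\le\psi_n(l)-\gamma_k$.
\item[(ii)] If $l$ is free, then $\norm{Te_l-m(l)e_{l^*}}_{n'}\le\lambda_k\big(\psi_n(l)-\psi_{n'}(l^*)\big)$.
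\item[(iii)] If $l$ is free, then $\norm{T(e_lf)-e_{l^*}Tf}\le C_1^{k+1}\beta_{n'}(l^*)\norm f$ for all $f$.
\item[(iv)] $\sum_{l'}|\widehat{Te_l}(l')|\,(a^{n'-n}l'-l)^2\le C_0$.
\end{enumerate}
\end{proposition}

The operator $F_i$ on $(i-1,i]$ satisfies (i)--(iv) with $k=0$. Indeed, if $l$ is not free, then $\dist{lN_i5^{-p}}>\frac1{60}$ for some $p\in(p_{i-1},p_i]$, so $|m_i(l)|\le1-8\gamma$. The left sides of (ii) and (iv) vanish. For free $l$ and any $j$ we have $|m_i(l+j)-m_i(j)|\le\frac\pi4\beta_{i-1}(l^*)$, which gives (iii). We therefore assign class $0$ to $F_i$.

Proposition \ref{prop:core} will be proved after two lemmas.

\subsection{Paths and decay of frequencies}

A \textbf{chain} on $(n',n]$ is a product $B=T_h\cdots T_1$, where $T_s$ is an operator $F_j$ or $P_j$ attached to the interval $(n_s,n_{s-1}]$, and $n=n_0>n_1>\dots>n_h=n'$. In this subsection we assume that (i)--(iv) are already known for all the factors.

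Expanding one factor at a time, we write $Be_l$ as a sum over \textbf{paths} $l=l_0,l_1,\dots,l_h$. If $l_{s-1}$ is free for $T_s$, we treat the main term in (ii) and the Fourier coefficients of the remainder as separate steps. Every step other than a main term is called an \textbf{event}. The weight of a path is the product of the coefficients along it, and the \textbf{mass} of a set of paths is the sum of the absolute values of their weights. The \textbf{jump} at step $s$ and the \textbf{total jump} are
\[
\delta_s=a^{n_s-n_{s-1}}l_s-l_{s-1},\qquad \delta=a^{n'-n}l_h-l_0=\sum_s a^{n_{s-1}-n}\delta_s .
\]
Only events can have a non-zero jump. A path which reaches the frequency $0$ stays there, because $T_s1=1$.

\begin{lemma}\label{lem:chain}
Let $B$ be a chain on $(n',n]$, and consider the paths starting from $l$.
\begin{enumerate}
\item We have $\norm{Bf}_{n'}\le\norm f_n$. The paths with at least $\nu\geq 0$ events have mass at most $2(1+\gamma)^{-\nu}$. In particular, $\norm{Bf}\le2\norm f$.
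\item The sum of $|\mathrm{weight}|\,\delta_s^2$ over all paths is at most $4C_0$. The sum of $|\mathrm{weight}|\,\delta^2$ is at most $16C_0$, and at most $16C_0a^{-2}$ if $T_1=F_n$.
\item Suppose that $l$ is free on $(n',n]$, and that each factor is an $F_j$ or has class less than $k$. Then $B$ satisfies \textup{(ii)} with the constant $\lambda_{k-1}$, and \textup{(iii)} with $8C_1^k$ in place of $C_1^{k+1}$.
\item Suppose that $lN_n$ is not free on $(n',n]$. Let $k'$ be the class of the first factor $T_s$ on whose interval it is not free. Then $\norm{Be_l}_{n'}\le\psi_n(l)-\gamma_{k'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Multiply the weight of every event by $1+\gamma$. For a single factor, the sum of $|\mathrm{weight}|\,\psi_{n_s}(l_s)$ is still at most $\psi_{n_{s-1}}(l_{s-1})$. This follows from (i) when the frequency is not free, and from (ii) and $(1+\gamma)\lambda_k\le1$ when it is free. Iterate, and use $\frac12\le\psi\le1$.

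(2) The parts of the path before and after step $s$ each have mass at most $2$, so (iv) gives the first bound. The others follow from Minkowski's inequality, since $\delta_1=0$ when $T_1=F_n$.

(3) Follow the main terms. By (1), the later factors do not increase the weighted norm of a remainder, and the bounds in (ii) telescope. For (iii), move the character past one factor at a time. The factors on each side have product of norm at most $2$, and the numbers $\beta$ that occur have sum at most $2\beta_{n'}(l^*)$.

(4) By (i) and (1), the claim holds for the chain $T_h\cdots T_s$. By (ii) and (1), it is preserved when $T_{s-1},\dots,T_1$ are added in turn.
\end{proof}

Put $\vep_k=3(1+\gamma)^{-M_k/4}$. The next lemma says that two nearby frequencies cannot both survive a long chain.

\begin{lemma}\label{lem:decay}
Suppose that $N_i$ is not $k$-resonant. Let $l,\eta$ be integers with $1\le|\eta|\le e^{H_k/2}$.
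\begin{enumerate}
\item If $k=0$, then $\min\{\norm{F_ie_l},\norm{F_ie_{l+\eta}}\}\le\vep_0$.
\item Let $k\ge1$. Let $B$ be a chain on $(n',n]$ whose factors have class less than $k$, where $i-2R_{k-1}\le n\le i$ and $R_k/2\le n-n'\le2R_k$. Then
\[
\min\{\norm{Be_l},\norm{Be_{l+\eta}}\}\le\vep_k+C\eta^{-2}.
\]
If $T_1=F_n$, the last term can be replaced by $C(a\eta)^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $|m_i(l)|>\vep_0$, and put $\xi=lN_i$. Then fewer than $M_0/4$ positions $p\in(p_{i-1},p_i]$ have $\dist{\xi5^{-p}}>\frac1{60}$. At every other position, the multiples of $5^p$ and of $5^{p-1}$ nearest to $\xi$ coincide. Hence, up to an error of at most $5^{p_{i-1}}/2$, the number $\xi$ is its nearest multiple of $5^{p_i}$ plus fewer than $M_0/4$ terms $n5^{p-1}$ with $|n|\le3$.

If the same holds for $l+\eta$, subtract the two expressions. We obtain a sum $V$ as in Definition \ref{def:res} with
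\[
|\eta N_i-V|\le5^{p_{i-1}}\le25N_i/a\le e^{-R_0}|\eta|N_i .
\]
So $N_i$ is $0$-resonant, a contradiction.

(2) Call a path short if it has fewer than $M_k/4$ events, all its jumps are at most $e^{H_k/2}$ in absolute value, and $|\delta|\le|\eta|/4$. By Lemma \ref{lem:chain} and Chebyshev's inequality, the other paths have mass at most
\[
2(1+\gamma)^{-M_k/4}+8C_0R_ke^{-H_k}+256C_0\eta^{-2}\le\vep_k+C\eta^{-2}.
\]
The last term gains a factor $a^{-2}$ if $T_1=F_n$. So it is enough to show that $l$ and $l+\eta$ cannot both start short paths.

Along a short path let $\xi_s=l_sN_{n_s}$, and let $x_s$ be a multiple of $5^{p_{n_s}}$ nearest to $\xi_s$. A step which is not an event changes neither $\xi_s$ nor $x_s$. At an event, $\xi_s$ changes by an integer multiple of $N_{n_s}$, and $x_s$ changes by an integer multiple of $5^{p_{n_s}}$. Both integers have absolute value at most
\[
5(|\delta_s|+1)\,a^{n_{s-1}-n_s}\le5(e^{H_k/2}+1)\exp(4R_0R_{k-1})\le e^{H_k}.
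\]

Take short paths from $l$ and from $l+\eta$, with total jumps $\delta$ and $\delta'$. Their initial values $\xi_0$ differ by $\eta N_n$, and their initial values $x_0$ differ by at most $|\eta|+1$ times $5^{p_n}$. Write the difference of the final values $\xi_h$ as $UN_i$, and the difference of the final values $x_h$ as $V$. Then $U$ and $V$ are sums of the form allowed in Definition \ref{def:res}. Moreover,
\[
U=a^{n-i}(\eta+\delta'-\delta),\qquad \tfrac12|\eta|\le|\eta+\delta'-\delta|\le2|\eta|,
\]
so $e^{-H_k}\le|U|\le e^{H_k}$. Finally,
\[
|UN_i-V|\le5^{p_{n'}}\le25\,a^{-R_k/2}N_i\le e^{-R_k}|U|N_i .
\]
Thus $N_i$ is $k$-resonant, a contradiction.
\end{proof}

\subsection{The induction on classes}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Let $i$ have class $k$, and assume the proposition for all smaller classes. Write $G,Z,P$ for $G_i,Z_i,P_i$. The lemmas above apply to the chain $G$. Put $\tau=\vep_0+a^{-2}$, which is as small as we wish. For functions, $O(\cdot)$ refers to the norm $\norm\cdot$.

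\medskip
\noindent\emph{Step 1. At most one frequency of $w$ survives.}
Fix $l$. Among the $j$ with $|j|\le\frac12e^{H_k/2}$, let $j_0$ maximize $\norm{Ge_{l+j}}$. By Lemma \ref{lem:decay}, $\norm{Ge_{l+j}}\le C\tau$ for all other $j$ in this range. In particular,
\[
\norm{Ge_l}>\tfrac12\quad\Longrightarrow\quad j_0=0.
\]
Since $w$ is smooth, we obtain $G(we_l)=\hat w(j_0)Ge_{l+j_0}+O(\tau)$. For $l=0$ this says that $Z=1+O(\tau)$. Hence $Z>0$, and the Neumann series $Z^{-1}=\sum_{\nu\ge0}(1-Z)^\nu$ gives $Z^{-1}=1+O(\tau)$. Therefore
\begin{equation}\label{eq:crude}
Pe_l=\hat w(j_0)\,Ge_{l+j_0}+O(\tau).
\end{equation}

\medskip
\noindent\emph{Step 2. Proof of \textup{(iii)} and \textup{(iv)}.}
We have
\[
P(e_lf)-e_{l^*}Pf=Z^{-1}\big(G(e_lwf)-e_{l^*}G(wf)\big).
\]
So (iii) follows from Lemma \ref{lem:chain}(3), with $C_1=16\norm w$.

For a function $f$ of the incoming phase, let $[f]=\sum_{l'}|\hat f(l')|(a^{n'-n}l')^2$. By Lemma \ref{lem:chain}(2), the second moment of the total jump of $G$ is at most $16C_0a^{-2}\le1$. It follows that $[Z]$ is bounded in terms of $w$ alone. So is $[Z^{-1}]$, because $[(1-Z)^\nu]\le\nu^2\norm{1-Z}^{\nu-1}[Z]$. The jump in (iv) is the sum of three jumps, which come from $w$, $G$ and $Z^{-1}$. Its second moment is therefore bounded in terms of $w$ alone, and we take this bound as $C_0$.

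\medskip
\noindent\emph{Step 3. A finer estimate.}
The error in \eqref{eq:crude} does not decrease with $k$, so it cannot be used at every stage of the induction. We claim the following. Let $0\le k'<k$ and $D=R_{k'}$. Suppose that $lN_i$ is free on $(i-\lceil2D\rceil,i]$, and that $\norm{Ge_l}>\frac12$. Then
\begin{equation}\label{eq:fine}
Pe_l=Ge_l+O(\vep_k+D^{-1}).
\end{equation}

Write $G=BA$, where $A$ consists of the fewest initial factors that cover at least $D$ levels. Let $\Delta$ be the number of levels covered by $A$. If a factor of $A$ has class $k''\ge1$, then Lemma \ref{lem:sep}(1) gives $R_{k''}^{10}\le S_{k''-1}<D$. So every factor of $A$ has class at most $k'$ and length at most $2D^{1/10}$. In particular, $\Delta\le\frac32D$.

Put $l'=a^\Delta l$. By freeness, $\beta_{i-\Delta}(l')\le a^{-D/2}$. So Lemma \ref{lem:chain}(3) gives
\begin{equation}\label{eq:shift}
Ae_l=e_{l'}+O(D^{-1}),\qquad A(we_l)=e_{l'}Aw+O(D^{-1}).
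\end{equation}

Next, expand $Aw=\sum_j\hat w(j)Ae_j$ into paths. Discard the paths with $|j|>D^2$, those with a jump larger than $D^2$ in absolute value, and those with at least $D^{1/3}$ events. By Lemma \ref{lem:chain}, their mass is $O(D^{-1})$.

In a remaining path, the events cover at most $2D^{1/3+1/10}$ levels. So there is a run of at least $\sqrt D$ consecutive levels without events. At the end of this run, the frequency is either $0$ or at least $a^{\sqrt D}\ge2D^2$ in absolute value. In the first case it stays $0$. In the second case its absolute value never decreases again, since $|l_s|\ge a(|l_{s-1}|-D^2)$. The final frequency has absolute value at most $3D^2a^\Delta\le e^{H_k/2}$. Thus
\[
Aw=\alpha+g+O(D^{-1}),
\]
where $\alpha$ is a constant, $\norm g\le2\norm w$, and all frequencies $\eta$ of $g$ satisfy $D^2\le|\eta|\le e^{H_k/2}$. Neither $\alpha$ nor $g$ depends on $l$.

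By \eqref{eq:shift}, $Ge_l=Be_{l'}+O(D^{-1})$, so $\norm{Be_{l'}}\ge\frac13$. Lemma \ref{lem:decay}(2) then gives $\norm{Be_{l'+\eta}}\le\vep_k+CD^{-4}$ for every frequency $\eta$ of $g$. Consequently,
\[
G(we_l)=\alpha\,Ge_l+O(\vep_k+D^{-1}).
\]
The hypotheses also hold for $l=0$, so $Z=\alpha+O(\vep_k+D^{-1})$. Dividing by $Z$ proves \eqref{eq:fine}.

\medskip
\noindent\emph{Step 4. Proof of \textup{(i)} and \textup{(ii)}.}
Let $C_2$ be an absolute constant which is valid in both \eqref{eq:crude} and \eqref{eq:fine}. Put $d_0=C_2\tau$, and $d_k=C_2(\vep_k+R_{k-1}^{-1})$ for $k\ge1$. Define
\[
\gamma_k=5\gamma-C_2\sum_{j=1}^k\vep_j-C_2\sum_{j=1}^{k-1}R_j^{-1}\quad(k\ge1),\qquad
\lambda_k=\frac1\gamma\sum_{j=0}^k\big(2C_1^{j+1}d_j\big)^{1/2}\quad(k\ge0).
\]
If $M$ is large and then $u$ is large, we have $d_0\le\gamma$, and $\gamma_k\ge\gamma$ and $\lambda_k\le\frac12$ for all $k$.

Suppose that $l$ is not free on the block. If $j_0\ne0$, or $k=0$, or $\norm{Ge_l}\le\frac12$, then \eqref{eq:crude} and Lemma \ref{lem:chain}(1) give
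\[
\norm{Pe_l}_{n'}\le1-8\gamma+d_0\le\psi_n(l)-6\gamma .
\]
Otherwise let $k'<k$ be as in Lemma \ref{lem:chain}(4), so that $\norm{Ge_l}_{n'}\le\psi_n(l)-\gamma_{k'}$. If $k'=0$, then \eqref{eq:crude} gives (i), because $\gamma_0-d_0\ge\gamma_k$. If $k'\ge1$, the first factor on which $lN_i$ is not free ends more than $S_{k'-1}\geq\lceil2R_{k'}\rceil$ levels before $i$. So \eqref{eq:fine} applies with $D=R_{k'}$. It gives (i), because $\gamma_{k'}-C_2(\vep_k+R_{k'}^{-1})\ge\gamma_k$.

Suppose now that $l$ is free on the block, and put $\beta=\beta_{n'}(l^*)$. By Lemma \ref{lem:chain}(3), $\norm{Ge_l}>\frac12$. Hence $\norm{Pe_l-Ge_l}\le d_k$, by \eqref{eq:crude} if $k=0$, and by \eqref{eq:fine} with $D=R_{k-1}$ if $k\ge1$. On the other hand, (iii) with $f=1$, applied to $P$ and to $G$, gives $\norm{Pe_l-Ge_l}\le2C_1^{k+1}\beta$. Taking the geometric mean and using \eqref{eq:gain}, we get
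\[
\norm{Pe_l-Ge_l}\le(\lambda_k-\lambda_{k-1})\big(\psi_n(l)-\psi_{n'}(l^*)\big).
\]
Together with Lemma \ref{lem:chain}(3), this proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Suppose first that $i_1$ is finite. Cover $(i_0,i_1]$ by consecutive blocks, starting from the right. Since $i_0$ is a cut, no block extends past it. Proposition \ref{prop:core} gives a suitable choice of digits in each block, for every incoming phase. The case $i_1=\infty$ follows by compactness.
\end{proof}

The same estimates allow us to aim at a small target.

\begin{lemma}\label{lem:aim}
For every $\sigma>0$, the following holds for all sufficiently large $k$, uniformly in $t$. Suppose that $N_i$ is not $k$-resonant, and that all levels in $(i-2R_k,i)$ have class less than $k$. Then there is a level $n'\in[i-2R_k,i)$ with this property. For every $\theta_{n'}$ and every arc of length $\sigma$, the digits in $(p_{n'},p_i]$ can be chosen so that $\theta_j\in J$ for $n'<j<i$ and $\theta_i$ lies in the arc.
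\end{lemma}

\begin{proof}
Construct a chain $G$ on $(n',i]$ as if $i$ had class $k$. Fix a smooth $f\ge0$ with integral $1$, supported in an arc of length $\sigma$. Since $Ge_0=1$, Lemma \ref{lem:decay}(2) gives $\norm{Ge_\eta}\le\vep_k+C(a\eta)^{-2}$ for $1\le|\eta|\le e^{H_k/2}$. As $|\hat f|\le1$, it follows that
\[
\norm{Gf-1}\le\vep_k\norm f+Ca^{-2}+2\sum_{|\eta|>e^{H_k/2}}|\hat f(\eta)|<1
\]
for large $k$. Thus $Gf>0$ everywhere. The same bound holds for every translate of $f$.
\end{proof}

\subsection{Intervals at rational scalings}

We will use a simple observation. Suppose that $x\in[0,1)$ has its first $i$ digits in base $a$ at most $\frac{a-1}2$, and that $\{a^ix\}\in[\frac18,\frac38]$. Then
\begin{equation}\label{eq:safe}
|x'-x|\le\tfrac18a^{-i}\quad\Longrightarrow\quad x'\in[0,1)\ \text{ and }\ \{a^jx'\}\le\tfrac12\quad(0\le j\le i).
\end{equation}
Indeed, $x'$ has the same first $i$ digits as $x$, and $\{a^ix'\}\le\frac12$.

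\begin{definition}
A compact set $\Gamma$ is \textbf{safely covered at $t$} if there is a level $i_*$ with the following property. For every $z\in\Gamma$ there is $y\in K_2$ such that $z-ty\in K_1$ and $\{a^i(z-ty)\}\in[\frac18,\frac38]$ for all $i\ge i_*$.
\end{definition}

\begin{lemma}\label{lem:start}
For every rational $t>0$, some non-degenerate interval $\Gamma\subset[0,1]$ is safely covered at $t$.
\end{lemma}

\begin{proof}
The number $N_0=t$ is $k$-resonant for all $k\ge k_0$, for some $k_0$. Let $i>R_{k_0}$ have class at least $k$, where $k>k_0$. Applying Lemma \ref{lem:baker} to the levels $0$ and $i$, with indices $k_0,\dots,k-1$, gives $i>S_{k-1}$. So every level $i>R_{k_0}$ has finite class.

Now count shadows in $(R_{k_0},Y]$ as in Lemma \ref{lem:sep}(2). A class $k>k_0$ shadows at most $8YR_k/S_{k-1}$ of these levels. A class $k\le k_0$ shadows at most $2R_k\big(1+(Y+2R_k)/S_{k-1}\big)$ of them. By \eqref{eq:scales}, there are arbitrarily large cuts.

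Take a cut $i_0>R_{k_0}$ with $p_{i_0}\ge0$, and let $\Gamma=a^{-i_0}[\frac18,\frac38]$. For $z\in\Gamma$, put $y_p=0$ for $p\le p_{i_0}$, and choose the later digits by Proposition \ref{prop:cover}. Then $ty\le\frac1{20}a^{-i_0}$. The claim follows from \eqref{eq:safe} and \eqref{eq:good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Part (1) follows from Lemma \ref{lem:start}. For (2), let $\mu(t)$ be the measure of $K_1+tK_2$. This function is upper semicontinuous.

Given $t'>0$ and $\vep>0$, cover $K_1+t'K_2$ by a finite union of open intervals of measure less than $\mu(t')+\vep$. There are parameters $t=5^ma^{-n}$ arbitrarily close to $t'$ with $n$ arbitrarily large. By Example \ref{ex:gaps}, these eventually satisfy $\mu(t)\le\frac34\mu(t')+2\vep$. Hence the infimum of $\mu$ on every open interval is $0$. So each set $\{\mu<1/j\}$ is open and dense, which proves (2).
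\end{proof}

\section{Opening small gaps}\label{sec:gaps}

\subsection{Sums of three Cantor sets}

In view of \eqref{eq:two}, we study $K_1+K_3$, where $K_3=K_2-K_2$ is the set with digits $\{-1,0,1\}$ in base $5$. A cylinder of generation $i$ is obtained by fixing the first $i$ digits.

\begin{lemma}\label{lem:three}
Let $I_1$ and $I_3$ be cylinders of $K_1$ and $K_3$, of generations $i$ and $j$. Suppose that $a^{-i-1}\le5^{-j}$ and $5^{-j-1}\le a^{-i}$. Then $I_1+I_3$ is the sum of the convex hulls of $I_1$ and $I_3$. In particular, $K_1+K_3=[-\frac14,\frac34]$.
\end{lemma}

\begin{proof}
The hulls have lengths $\frac12a^{-i}$ and $\frac125^{-j}$. The gaps between the hulls of their children have lengths $\frac12a^{-i-1}$ and $\frac125^{-j-1}$. So replacing either hull by the union of the hulls of its children does not change the sum. Subdivide $I_1$ if $a^{-i-1}\ge5^{-j-1}$, and subdivide $I_3$ otherwise. The two inequalities are preserved. Repeating this, both generations tend to infinity, and compactness gives the claim.
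\end{proof}

For $q\ge1$, let $\Omega_q\subset\T$ be the compact set of all $x+v$ modulo $1$, where $x\in K_1$, $v\in K_3$ and $\{a^qx\}\in[\frac18,\frac38]$.

\begin{lemma}\label{lem:full}
For every infinite set $\mathcal C$ of positive integers, $\bigcup_{q\in\mathcal C}\Omega_q$ has full measure in $\T$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:three}, any $\zeta\in\T$ can be written as $x+v$ with $x\in K_1$ and $v\in K_3$. For $q\in\mathcal C$, let $I_1$ be the cylinder given by the first $q$ digits of $x$ followed by the digit $\lfloor a/4\rfloor$. Let $I_3\ni v$ be the cylinder of the least generation $j$ with $5^{-j}\le a^{-q-1}$.

By Lemma \ref{lem:three}, $I_1+I_3$ is an interval of length at least $\frac12a^{-q-1}$. It lies in $\Omega_q$, and within distance $a^{-q}$ of $\zeta$. So the complement of the union has no Lebesgue density point.
\end{proof}

\subsection{Crossing an exact resonance}

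At the parameters $t=(5^\kappa-1)5^ma^{-n}$ of Example \ref{ex:gaps}, the level $n$ has infinite class. So Proposition \ref{prop:cover} cannot take us across it. We now show that it can be crossed for most $z$.

\begin{proposition}\label{prop:cross}
For every $\vep>0$, there are positive integers $\kappa,n_*$ and a compact set $\Omega\subset\T$ of measure at least $1-\vep$ with the following property. Let $t=(5^\kappa-1)5^ma^{-n}$ with $m,n\ge0$. Let $i_0\le n-n_*$ be a cut for $t$ with $p_{i_0}\ge0$, and suppose that $a^nz\in\Omega$. Then any digits $y_1,\dots,y_{p_{i_0}}$ can be completed to a point $y\in K_2$ such that
\[
\{a^i(z-ty)\}\le\tfrac12\quad(i>i_0),\qquad \{a^i(z-ty)\}\in[\tfrac18,\tfrac38]\quad(i\ge n+n_*).
\]
\end{proposition}

\begin{proof}
\emph{Choice of constants.}
For the scaling $1$, the level $0$ has infinite wide class. By Lemma \ref{lem:sep}(3), the set $\mathcal C$ of positive wide cuts for this scaling is infinite. By Lemma \ref{lem:full}, we can choose $L$ so that
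\[
\Omega=\bigcup_{q\in\mathcal C,\ q\le L}\Omega_q
\]
has measure at least $1-\vep$.

Choose $k\geq 1$ so large that $R_k\ge L+3$ and Lemma \ref{lem:aim} applies with $\sigma=a^{-L-3}/10$. By Lemma \ref{lem:sep}(3), the scaling $1$ has a wide cut $q_1\in[-20R_k,-10R_k]$. Put $q_0=q_1-L-3$ and $n_*=\lceil30R_k\rceil$. Define $\kappa$ by $5^\kappa a^{q_0}\in(\frac1{25},\frac15]$, and let $c=5^\kappa-1$.

From now on we subtract $n$ from all levels and $m$ from all digit positions. This replaces $t$ by the scaling $c$, and preserves classes, cuts and the recursion \eqref{eq:rec}. Level $0$ is now the only level of infinite class. We have
\begin{equation}\label{eq:positions}
p_{q_0}\le0,\qquad 5^{-p_{q_1}}\le10\,a^{-L-3},\qquad p_{q_1}<p_{-1}\le\kappa<p_0 .
\end{equation}

\emph{Every wide cut $q$ for the scaling $1$ with $|q|\le20R_k$ is a cut for $c$.}
Let $i>q$ have finite class $k'\ge1$ for $c$. Suppose first that its wide class for the scaling $1$ is at most $k$. Since $c=5^\kappa(1-5^{-\kappa})$ and $5^{-\kappa}\le e^{-R_k}$, this wide class is at least $k'$. So $i$ does not shadow $q$. In the remaining case, Lemma \ref{lem:sep}(1) gives $i>S_k$, and it also gives $i>S_{k'-1}$. Then $i-2R_{k'}\ge i/2>q$, and again $i$ does not shadow $q$.

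\emph{Choice of digits.}
Write $a^nz\equiv x+v''-v'$ modulo $1$, where $x\in K_1$, $v',v''\in K_2$, and $\{a^qx\}\in[\frac18,\frac38]$ for some $q\in\mathcal C$ with $q\le L$. We prescribe two groups of digits in advance.
\begin{enumerate}
\item[(a)] For $p_{q_0}<p\le p_{q_1}$, let $y_p$ be the $p$-th digit of $v'$, or $0$ if $p\le0$.
\item[(b)] For $p_{-1}<p\le p_q$, let $y_p$ be the $(p-\kappa)$-th digit of $v''$, or $0$ if $p\le\kappa$.
\end{enumerate}
With the digits (a) fixed, there is an arc of length $\sigma$ such that, if $\theta_{q_0}$ lies in it, then $\theta_j\in J$ for $q_0\le j\le q_1$. To see this, start from $J$ at level $q_1$ and go backwards. The preimage of an arc under \eqref{eq:rec} consists of $a$ equally spaced arcs, and one of them lies in $J$.

Lemma \ref{lem:aim} applies at the level $q_0$. Indeed, $R_k\le|q_0|\le S_k$, so $N_{q_0}$ is not $k$-resonant by Lemma \ref{lem:baker}. Also, all levels in $(q_0-2R_k,q_0)$ are within $S_{k-1}$ of $0$, so they have class less than $k$. Let $n'$ be the level provided by that lemma. It comes after the cut $i_0-n$.

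We now choose the remaining digits in order. Use Proposition \ref{prop:cover} from the cut $i_0-n$ to the level $n'$. Use Lemma \ref{lem:aim} to bring $\theta_{q_0}$ into the arc above, and insert the digits (a). Use Proposition \ref{prop:cover} from the cut $q_1$ to the level $-1$, and insert the digits (b). Finally, use Proposition \ref{prop:cover} from the cut $q$ onwards.

By \eqref{eq:good}, the required inequalities hold at all levels after $i_0-n$, except possibly at $0,\dots,q$. For these levels, let $y',y''$ be as in \eqref{eq:two}. By (a), (b) and \eqref{eq:positions},
\[
|y'-v'|\le\tfrac145^{-p_{q_1}}\le\tfrac1{16}a^{-q},\qquad |y''-v''|\le\tfrac145^{\kappa-p_q}\le\tfrac1{16}a^{-q}.
\]
So $a^n(z-ty)$ is congruent modulo $1$ to a number within $\frac18a^{-q}$ of $x$. Now \eqref{eq:safe} gives the inequalities at the levels $0,\dots,q$.
\end{proof}

\subsection{Construction of the counterexample}

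Call $t$ \textbf{special} if $ta^n$ is a power of $5$ or a difference of two powers of $5$, for some $n\ge0$. The following lemma is one step of the construction.

\begin{lemma}\label{lem:step}
Let $t'$ be special, and let $\Gamma'\subset[0,1]$ be safely covered at $t'$. For every $\vep>0$, there are a special $t$ with $|t-t'|<\vep$, an integer $n>1/\vep$, and a compact set $\Gamma\subset\Gamma'$ such that
\begin{enumerate}
\item $\Gamma$ is safely covered at $t$, and $\Gamma'\setminus\Gamma$ has measure at most $\vep$;
\item $K_1+tK_2$ does not meet $a^{-n}(\frac34+\Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\kappa,n_*,\Omega$ from Proposition \ref{prop:cross}, and put $c=5^\kappa-1$. Let $n'$ be an exponent showing that $t'$ is special, and let $i_*$ be the level in the definition of safe covering. For a large integer $K$, put
\[
X=\lceil R_K\rceil,\qquad \rho=\tfrac1{100}\,a^{-2X}\min\{1,t'\}.
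\]
We take $K$ so large that $X>\max\{n',i_*\}$, $t'a^X\ge2$ and $\rho<\vep$. We look for $t=c5^ma^{-n}$ with $|t-t'|\le\rho$ which has a cut in $[X,2X]$.

Since $\log a/\log5$ is irrational, the integers $n$ for which some $m\ge0$ gives $|t-t'|\le\rho$ have density at least $\rho/(2t')$.

Call $n$ bad if, for some finite $k\ge K+2$, the scaling $c$ has a level $q$ of class $k$ with $X<q+n\le2X+2R_k$. Let $Y\ge2X$. For $1\le n\le Y$, such a level satisfies $|q|\le Y+2R_k$. By Lemma \ref{lem:sep}(2), there are at most $4Y/S_{k-1}$ of these levels, and each makes at most $3R_k$ integers bad. So the bad integers have upper density at most
\[
12\sum_{k\ge K+2}\frac{R_k}{S_{k-1}}\le\exp(-R_K^2/2).
\]
For large $K$ this is less than $\rho/(2t')$, since $\log(1/\rho)$ grows only linearly in $R_K$. We can therefore choose $t=c5^ma^{-n}$ with $|t-t'|\le\rho$, where $n$ is not bad and $n>\max\{2X+n_*,1/\vep\}$.

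Since $n$ is not bad, no level of class at least $K+2$ for $t$ shadows a level in $[X,2X]$. Next, $|t/t'-1|\le\frac12e^{-R_K}$, so $ta^{n'}$ is $k$-resonant for every $k\le K$. Thus the level $n'$ has class at least $K+1$ for $t$. Apply Lemma \ref{lem:sep}(2) around $n'$ with $Y=2X$, and use \eqref{eq:scales}. It shows that the classes $1,\dots,K+1$ shadow fewer than $X$ levels in $[X,2X]$. Hence $t$ has a cut $i_0\in[X,2X]$, and $p_{i_0}\ge0$.

Let $\Gamma=\{z\in\Gamma'\mid a^nz\in\Omega\}$. Then $\Gamma'\setminus\Gamma$ has measure at most $\vep$. For $z\in\Gamma$, let $\tilde y\in K_2$ be given by the safe covering at $t'$. Keep its digits up to $p_{i_0}$, and complete them to $y$ by Proposition \ref{prop:cross}. Then
\[
|(z-ty)-(z-t'\tilde y)|\le\rho+\tfrac1{20}a^{-i_0}\le\tfrac18a^{-i_0}.
\]
By \eqref{eq:safe}, $z-ty$ lies in $[0,1)$ and satisfies the inequalities at the levels $0,\dots,i_0$. Proposition \ref{prop:cross} takes care of the later levels. This proves (1), and (2) is \eqref{eq:gap}.
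\end{proof}

We can now prove the main theorem.

\begin{retheorem}{thm:main}
For every sufficiently large $u$, there is a dense set of $t>0$ for which $K_1+tK_2$ has positive Lebesgue measure and empty interior.
\end{retheorem}

\begin{proof}
Let $I_0\subset(0,\infty)$ be any non-degenerate compact interval. Choose $t_0=5^ma^{-n}$ in its interior, with $m,n\ge0$. By Lemma \ref{lem:start}, an interval $\Gamma_0\subset[0,1]$ of length $\ell>0$ is safely covered at $t_0$.

Suppose that $t_{s-1}$ is special and lies in the interior of $I_{s-1}$, and that $\Gamma_{s-1}$ is safely covered at $t_{s-1}$. Apply Lemma \ref{lem:step} with $\vep\le2^{-s-1}\ell$ so small that the resulting parameter $t_s$ is also in the interior of $I_{s-1}$. We obtain $t_s$, $n_s$ and $\Gamma_s$. The compact set $K_1+t_sK_2$ has positive distance from $a^{-n_s}(\frac34+\Z)$. So there is a compact interval $I_s\subset I_{s-1}$, of length at most $2^{-s}$ and with $t_s$ in its interior, such that
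\[
(K_1+tK_2)\cap a^{-n_s}\big(\tfrac34+\Z\big)=\varnothing\qquad(t\in I_s).
\]

Let $t$ be the common point of the intervals $I_s$. Since $n_s\to\infty$, the set $K_1+tK_2$ contains no interval. On the other hand, $\Gamma=\bigcap_s\Gamma_s$ has measure at least $\ell/2$, and $\Gamma\subset K_1+t_sK_2$ for every $s$. Letting $s\to\infty$ and using compactness, we get $\Gamma\subset K_1+tK_2$. Thus $K_1+tK_2$ has positive measure.
\end{proof}

\end{document}
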